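\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[hidelinks]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem*{introthm}{Theorem}
\newtheorem*{introcor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newcommand{\para}{\par\medskip\refstepcounter{subsection}\noindent\textbf{\thesubsection.}\ }
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bK}{\mathbf{K}}
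\newcommand{\bR}{\mathbf{R}}
\newcommand{\bT}{\mathbf{T}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Cone}{Cone}

\title[Finite $p$-groups acting on products of spheres]{The virtual rank of finite $p$-groups acting freely on products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finite $p$-group acting freely on a product of $k$ spheres has a subgroup of index bounded in terms of $p$ and $k$, all of whose subgroups can be generated by $k$ elements. In particular, the rank conjecture holds for $(\Z/p^N)^r$ when $N$ is large in terms of $p$ and $k$. There is no restriction on the prime $p$, on the dimensions of the spheres, or on the action in cohomology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime, let $k\geq 1$, and let $X$ be a finite-dimensional CW complex with
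\[ X\simeq S^{n_1}\times\dots\times S^{n_k},\qquad n_1,\dots,n_k\geq 1. \]
Write $k_o$ for the number of $n_l$ that are odd. (The product of spheres itself carries a free action of a torus of dimension $k_o$, hence of every finite abelian group with $k_o$ generators.)

The rank conjecture, which goes back to work of Smith and Conner \cite{Smi44,Con57}, predicts that an abelian $p$-group acting freely on $X$ can be generated by $k$ elements. It is one half of the conjecture of Benson--Carlson \cite{BC87} that
\[ h(G)=r(G) \]
for every finite group $G$. Here $h(G)$ is the least $k$ such that $G$ acts freely on a finite complex $X$ as above, and $r(G)$ is the largest rank of an elementary abelian subgroup of $G$. We show that, for each prime, the rank conjecture is true up to an index that does not depend on the dimensions $n_l$. In this form it extends to non-abelian groups:

\begin{introthm}
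Let $p$ be a prime and let $k\geq1$. There is a constant $C=C(p,k)$ with the following property. If a finite $p$-group $G$ acts freely on a complex $X$ as above, then $G$ has a characteristic subgroup $G_0$ such that:
\begin{enumerate}
\item $[G:G_0]\leq C$.
\item Every subgroup of $G_0$ can be generated by $k_o$ elements.
\end{enumerate}
\end{introthm}

For groups that are large in every direction the index plays no role, and we obtain sharp statements.

\begin{introcor}
Let $p$ be a prime and let $k\geq 1$. There is an integer $N(p,k)$ such that if $N\geq N(p,k)$ and $(\Z/p^N)^r$ acts freely on a complex $X$ as above, then $r\leq k_o$.
\end{introcor}

(A subgroup of $(\Z/p^N)^r$ of index less than $p^N$ still needs $r$ generators. In the body of the paper we prove this corollary first, and derive the theorem from it.)

\begin{introcor}
Let $H$ be a uniform pro-$p$ group of dimension $d\geq 1$. Then for all sufficiently large $N$, the group $G=H/H^{p^N}$ satisfies the Benson--Carlson conjecture: $h(G)=r(G)=d$.
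\end{introcor}

(These groups contain a large homocyclic subgroup of rank $d$, and act freely on a product of $d$ linear spheres. For instance, if $p$ is odd and $N$ is large, the kernel of $\GL_n(\Z/p^N)\to\GL_n(\Z/p)$ needs exactly $n^2$ spheres.)

The theorem is Theorem \ref{thm_pgroups} below, and the two corollaries are Corollaries \ref{cor_free} and \ref{cor_uniform}. They rest on Theorem \ref{thm_isotropy}, which produces fixed points for actions that need not be free. All of these results use only the cohomology ring of $X$, so they also apply to spaces such as $\mathrm{U}(k)$ and the complex Stiefel manifolds.

Earlier results on the rank conjecture are of two kinds. Those of the first kind restrict the number of spheres, or require their dimensions to be close to one another. The conjecture is known for $k=1$ \cite{Smi44}, for $k=2$ \cite{Hel59}, and for $k=3$ when $p=2$ \cite{Car87}. For spheres of equal dimension, it was proved by Carlsson \cite{Car82} for homologically trivial actions, and by Adem--Browder \cite{AB88} for all actions, apart from the dimensions $1,3,7$ at $p=2$. Okutan--Yal\c{c}\i n \cite{OY13} treat dimensions that are large compared with their differences. For arbitrary dimensions, a theorem of Browder \cite{Bro83} gives the bound $r\leq 2^k-1$ for a homologically trivial free action of $(\Z/p)^r$.

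Results of the second kind allow arbitrary dimensions, and rely on commutative models for cochains. Halperin and Allday--Halperin \cite{Hal77,AH78} used rational homotopy theory to show that a torus acting freely on $X$ has dimension at most $k_o$. Hanke \cite{Han09} used tame homotopy theory to prove the same bound for $(\Z/p)^r$ when $p>3(n_1+\dots+n_k)$. This is the closest predecessor of our theorem. For a fixed prime it covers only finitely many products of spheres, and it covers none when $p=2$ or $3$. The point of view that actions of $(\Z/m)^r$ with $m$ large should resemble torus actions has been developed, for a fixed manifold, by Mundet i Riera \cite{MiR24}.

We would like to run Halperin's argument at a fixed prime. There are two obstacles. First, cochains with $p$-power torsion coefficients have no commutative model. Second, the denominators needed to compare them with rational forms grow with the cohomological degree, and we have no bound on the degrees that occur. Our way around both obstacles is to take an ultraproduct of a sequence of counterexamples, with coefficients in $\Z/p^N$ for growing $N$, and to invert $p$ only afterwards. The same order of operations is used in Taylor--Wiles patching (see \cite{Sch18,Pan22} for the use of ultrafilters, and \cite{AHTW26} for patched complexes localised in characteristic $0$). We need no results from that subject.

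Here is an outline of the argument. In the ultraproduct, the dimensions $n_l$ become non-standard integers. Cochain operations of fixed arity change degrees by standard amounts, so the limit is still an $E_\infty$-algebra, with an extra grading by the non-standard integers. Inverting $p$ makes it commutative, and does not make it zero, because $N\to\infty$. A weight argument then replaces the cochains of $BG$ by a ring $P$ of `polynomials of non-standard degree' in $r$ variables. The ring $P$ is not Noetherian, and one cannot argue by induction on its degrees. However, the degrees of the monomials in finitely many generators form a well-ordered set, and this is enough to construct a Sullivan model over $P$. The model supplies $k_o$ equations in $r$ unknowns, together with one auxiliary equation and unknown for each even sphere. If $r>k_o$, we solve these equations over $\overline{\Q}_p$ at each finite level, and the solutions force $N$ to be bounded.

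Two limitations should be stated. We do not prove the rank conjecture for $(\Z/p)^r$ itself, since the method needs the exponent to be large. Also, the proof is by compactness, and it gives no explicit value for $C(p,k)$ or $N(p,k)$.

\subsection*{Notation}

A \emph{cohomology product of $k$ spheres} is a finite-dimensional CW complex $X$, with finitely generated integral homology, such that $H^*(X,\Z)$ is isomorphic as a graded ring to $H^*(S^{n_1}\times\dots\times S^{n_k},\Z)$ for some $n_1,\dots,n_k\geq 1$. We write $k_o=k_o(X)$ and $k_e=k_e(X)$ for the numbers of odd and even $n_l$. An action of a finite group $G$ on $X$ always means a $G$-CW structure, and $X_G=EG\times_G X$ denotes the Borel construction. We write $C^*(-,\Lambda)$ for normalised singular cochains with coefficients in a ring $\Lambda$.

If $G$ is a finite group, then $d(G)$ is its minimal number of generators, and $\rk(G)$ is the maximum of $d(H)$ over all subgroups $H\leq G$. We write $G^{m}$ for the subgroup generated by $m$th powers. Our reference for powerful and uniform groups is \cite{DDMS99}. We fix an algebraic closure $\overline{\Q}_p$ of $\Q_p$, with valuation ring $\overline{\Z}_p$.

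\section{Preliminaries in differential graded algebra}\label{sec_algebra}

\para Let $\Gamma$ be a totally ordered abelian group containing $\Z$, in which $1$ is the least positive element. A \emph{$\Gamma$-complex} is a $\Q$-vector space
\[ V=\bigoplus_{(\gamma,j)\in\Gamma\times\Z}V^{\gamma,j} \]
with a differential of bidegree $(0,1)$. An element of $V^{\gamma,j}$ is called homogeneous. Its \emph{degree} is $2\gamma+j\in\Gamma$, and its \emph{parity}, which governs all signs, is that of $j$. For $\delta\in\Gamma$ we write $V_\delta$ and $H^\delta(V)$ for the degree $\delta$ parts of $V$ and $H(V)$.

In this section, algebras and modules are taken in the category of $\Gamma$-complexes, algebras have units, and `commutative' means graded commutative. A module over an algebra is \emph{semifree} if it has a well-ordered homogeneous basis such that the differential of each basis element lies in the span of the earlier ones. It is \emph{finite semifree} if this basis can be chosen finite.

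We use the following standard facts, whose proofs are unaffected by the extra grading (see \cite{KM95,Hin97}). Tensoring with a semifree module preserves quasi-isomorphisms. Quasi-isomorphic semifree modules are homotopy equivalent. Any morphism $S\to A$ of commutative algebras factors as $S\to\widetilde A\to A$, where $\widetilde A$ is a commutative algebra that is semifree as an $S$-module, and $\widetilde A\to A$ is a quasi-isomorphism.

Let $\cE$ be the Barratt--Eccles operad. It is an $E_\infty$-operad over $\Z$, and its degree $0$ part is the associative operad. Thus a morphism of $\cE$-algebras is also a morphism of associative algebras.

\begin{lemma}\label{lem_rectification}
There is a functor $W$ from $\cE$-algebras in $\Gamma$-complexes to commutative algebras, and a natural chain of quasi-isomorphisms of $\cE$-algebras joining $A$ to $WA$.
\end{lemma}

\begin{proof}
This is the conversion theorem of \cite[Part II, \S1]{KM95}; see also \cite{Hin97}. Let $\mathbb{E}$ and $\mathbb{C}$ be the free $\cE$-algebra and free commutative algebra monads. The chain is given by the bar constructions
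\[ A\longleftarrow B(\mathbb{E},\mathbb{E},A)\longrightarrow B(\mathbb{C},\mathbb{E},A)=WA, \]
which respect the $\Gamma$-grading. The first arrow is always a quasi-isomorphism. The second is one because $\mathbb{E}V\to\mathbb{C}V$ is a quasi-isomorphism for every $\Gamma$-complex $V$: the maps $\cE(n)\otimes\Q\to\Q$ are quasi-isomorphisms, and coinvariants under a finite group are exact over $\Q$.
\end{proof}

The next lemma is a functorial version of Sullivan's principle that a grading endomorphism forces formality \cite[\S12]{Sul77}.

\begin{lemma}\label{lem_formality}
Fix an integer $\lambda>1$. Let $B$ be a commutative algebra with an endomorphism $\psi$. Suppose that $H^{\gamma,j}(B)=0$ for $j$ odd, and that $\psi$ acts on $H^{\gamma,2w}(B)$ by $\lambda^w$, for all $\gamma\in\Gamma$ and $w\in\Z$. Then there are quasi-isomorphisms of commutative algebras
\[ B\longleftarrow B'\longrightarrow H(B), \]
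functorial in $(B,\psi)$, which induce the same map $H(B')\to H(B)$.
\end{lemma}

\begin{proof}
Let $\Omega=\Q[\theta,d\theta]$ be the algebra of polynomial forms on the unit interval, placed in $\Gamma$-degree $0$. For $w\in\Z$, set
\[ B(w)=\{\omega\in B\otimes\Omega \mid \psi(\omega(0))=\lambda^w\omega(1)\}. \]
This is the kernel of a surjective map of complexes $B\otimes\Omega\to B$ that induces $\psi-\lambda^w$ in cohomology. That map is bijective on $H^{\gamma,j}(B)$ if $j\neq 2w$, and zero if $j=2w$. It follows that $H^{\gamma,j}(B(w))=0$ for $j<2w$, and that evaluation at $0$ identifies $H^{\gamma,2w}(B(w))$ with $H^{\gamma,2w}(B)$.

Let $B'(w)\subset B(w)$ be the subcomplex spanned by the elements with $j<2w$ and the cocycles with $j=2w$. Then $B'(w)B'(w')\subset B'(w+w')$, so the external direct sum $B'=\bigoplus_w B'(w)$ is a commutative algebra. Define $B'\to B$ by evaluation at $0$. Define $B'\to H(B)$ on $B'(w)$ to be zero for $j<2w$, and to be $\omega\mapsto[\omega(0)]$ for $j=2w$. Both are morphisms of algebras, and both are quasi-isomorphisms by the first paragraph.
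\end{proof}

\begin{definition}\label{def_admissible}
A commutative algebra $P$ with zero differential is \emph{admissible} if it has no non-zero odd elements, $P_\delta=0$ for $\delta<0$, and each $P_\delta$ is a flat $P_0$-module. We then write $P_+=\bigoplus_{\delta\geq2}P_\delta$, and $\overline M=M/P_+M$ for any $P$-module $M$.
\end{definition}

\begin{lemma}\label{lem_lifting}
Let $P$ be admissible, and let $M$ be a $P$-module with a homogeneous basis whose degrees form a well-ordered subset of $\Gamma$. Then:
\begin{enumerate}
\item If $n\in\Gamma$ and $H^\delta(\overline M)=0$ for all $\delta<n$, then $H^n(M)\to H^n(\overline M)$ is surjective.
\item If $\overline M$ is acyclic, then so is $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E_\delta$ be the $\Q$-span of the basis elements of degree $\delta$. Define the \emph{height} of a non-zero element of $M=\bigoplus_\delta P\otimes E_\delta$ to be the largest $\delta$ for which it has a non-zero component. Since $P$ lies in non-negative degrees, the differential raises height by at most $1$. Its component from
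\[ P_\epsilon\otimes E_\delta=P_\epsilon\otimes_{P_0}\overline M_\delta \]
to $P_\epsilon\otimes E_{\delta+1}$ is $1\otimes\overline d$, where $\overline d$ is the differential of $\overline M$.

Let $z$ be a homogeneous cocycle of height $\delta$, with top component $z_\delta\in P_\epsilon\otimes E_\delta$. Then $(1\otimes\overline d)z_\delta=0$. Suppose that $H^\delta(\overline M)=0$. Since $P_\epsilon$ is flat over $P_0$, we have $z_\delta=(1\otimes\overline d)w$ for some homogeneous $w\in P_\epsilon\otimes E_{\delta-1}$. The cocycle $z-dw$ is then zero or of smaller height. Heights lie in a well-ordered set, so this step can be repeated only finitely often. This proves (2).

For (1), it suffices to show that $H^{n+1}(P_+M)=0$. A cocycle of degree $n+1$ in $P_+M$ has height less than $n$, so the step above applies to it. Moreover $\epsilon>0$, so $w\in P_+M$. Repeating the step shows that the cocycle is a coboundary in $P_+M$.
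\end{proof}

By Dickson's lemma, the submonoid of $\Gamma$ generated by finitely many positive elements is well-ordered. This allows us to use Lemma \ref{lem_lifting} in place of the usual induction on degree. The last paragraph of the next proof is Halperin's passage to the associated pure model \cite{Hal77}.

\begin{proposition}\label{prop_model}
Let $P$ be admissible, and let $A$ be a commutative $P$-algebra satisfying the following conditions:
\begin{enumerate}
\item As a $P$-module, $A$ is semifree, and is quasi-isomorphic to a finite semifree module.
\item There is an isomorphism of $P_0$-algebras
\[ H(\overline A)\cong P_0[y_1,\dots,y_b]/(y_1^2,\dots,y_b^2)\otimes\textstyle\bigwedge(x_1,\dots,x_a), \]
where the $x_l$ are odd, the $y_l$ are even, and all are homogeneous of positive degree.
\end{enumerate}
Then there are homogeneous elements
\[ f_1,\dots,f_a\in P_+[y_1,\dots,y_b],\qquad h_l\in y_l^2+P_+[y_1,\dots,y_b]\quad(1\leq l\leq b) \]
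of positive degree, such that the kernel of $P\to H(A)$ is contained in the ideal $(f_1,\dots,f_a,h_1,\dots,h_b)$ of $P[y_1,\dots,y_b]$.
\end{proposition}

\begin{proof}
Let $K$ be the free commutative $P_0$-algebra on the $x_l$, the $y_l$, and odd generators $z_1,\dots,z_b$, with differential $d_0x_l=d_0y_l=0$ and $d_0z_l=y_l^2$. Choose cocycles of $\overline A$ representing the $x_l$ and $y_l$, and elements whose differentials are the squares of the representatives of the $y_l$. These choices define a morphism of $P_0$-algebras $\overline\varphi:K\to\overline A$. It is a quasi-isomorphism, because $y_1^2,\dots,y_b^2$ is a regular sequence.

List the generators of $K$ as $v_1,\dots,v_m$, in non-decreasing order of degree, and let $K_j$ be the $P_0$-subalgebra generated by $v_1,\dots,v_j$. Since $\deg y_l\geq2$, we have $\deg z_l>\deg y_l$. Hence $d_0v_{j+1}\in K_j$ for every $j$.

We construct by induction a differential on the free commutative $P$-algebra $M_j$ on $v_1,\dots,v_j$, with $dv_i\in M_{i-1}$ for $i\leq j$, and a morphism of $P$-algebras $\varphi_j:M_j\to A$. We require that these reduce modulo $P_+$ to $d_0$ and to $\overline\varphi|_{K_j}$. We start with $M_0=P$.

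Suppose that $\varphi_j$ has been constructed. The monomials in $v_1,\dots,v_j$ form a semifree basis of $M_j$, and their degrees form a well-ordered set. By (1), $A$ is homotopy equivalent to a finite semifree module. So $\Cone(\varphi_j)$ is homotopy equivalent to a module of the kind considered in Lemma \ref{lem_lifting}, and the conclusions of that lemma hold for it. Its reduction is $\Cone(\overline\varphi|_{K_j})$, which is quasi-isomorphic to $K/K_j$.

If $j<m$, let $v=v_{j+1}$ and $n=\deg v$. Every monomial outside $K_j$ has degree at least $n$, so $K/K_j$ vanishes in degrees below $n$. We describe cocycles in the cone of a map $\varphi$ as pairs $(\mu,\alpha)$ with $d\mu=0$ and $\varphi(\mu)=d\alpha$. The pair $(d_0v,\overline\varphi(v))$ is a cocycle of degree $n$ in $\Cone(\overline\varphi|_{K_j})$. By Lemma \ref{lem_lifting}(1), its class lifts to $\Cone(\varphi_j)$. After adding a coboundary, we obtain a homogeneous cocycle $(\mu,\alpha)$ that reduces to $(d_0v,\overline\varphi(v))$ exactly. Setting $dv=\mu$ and $\varphi_{j+1}(v)=\alpha$ completes the inductive step.

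By Lemma \ref{lem_lifting}(2), $\varphi_m:M_m\to A$ is a quasi-isomorphism. Let
\[ \pi:M_m\to P[y_1,\dots,y_b] \]
be the map of graded $P$-algebras that fixes the $y_l$ and kills the odd generators. Put $f_l=\pi(dx_l)$ and $h_l=\pi(dz_l)$. These have the required form, since $d$ reduces to $d_0$. We have $\pi(dy_l)=0$, because $P[y_1,\dots,y_b]$ has no odd elements. By the Leibniz rule, $\pi$ therefore maps every coboundary into $(f_1,\dots,f_a,h_1,\dots,h_b)$. An element of $P$ that vanishes in $H(A)$ is a coboundary in $M_m$, and is fixed by $\pi$, so it lies in this ideal.
\end{proof}

\section{Equivariant cochains}\label{sec_cochains}

Fix a prime $p$ and integers $r,N\geq 1$, and put $\Lambda=\Z/p^N$. Let $T=(S^1)^r$, and let $G=T[p^N]\cong(\Z/p^N)^r$. We have $H^*(BT,\Lambda)=\Lambda[t_1,\dots,t_r]$, where $t_1,\dots,t_r$ are the first Chern classes of the coordinate characters. We abbreviate this ring to $\Lambda[t]$.

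\begin{lemma}\label{lem_BG}
There are classes $s_1,\dots,s_r\in H^1(BG,\Lambda)$ whose square-free monomials form a basis of $H^*(BG,\Lambda)$ over $\Lambda[t]$.
\end{lemma}

\begin{proof}
Take the coordinate homomorphisms $G\to\Lambda$. The fibre of $BG\to BT$ is the torus $T/G$, and $\pi_1(T/G)\to G$ is reduction modulo $p^N$. The square-free monomials therefore restrict to a basis of $H^*(T/G,\Lambda)$, and we can apply the Leray--Hirsch theorem.
\end{proof}

\para Let $X$ be a cohomology product of $k$ spheres with an action of $G$. We write $R=C^*(BG,\Lambda)$, and regard $C^*(X_G,\Lambda)$ as a right $R$-module. The base point of $BG$ gives an augmentation $R\to\Lambda$, and $X$ is the fibre of $X_G\to BG$ over this point. The following lemma is a form of the Hirsch--Brown model (compare \cite[Chapter 1]{AP93}).

\begin{lemma}\label{lem_HB}
Suppose that $G$ acts trivially on $H^*(X,\Z)$. Then there is a semifree $R$-module $M$ with $2^k$ basis elements, and a quasi-isomorphism of $R$-modules $M\to C^*(X_G,\Lambda)$, such that the induced map $M\otimes_R\Lambda\to C^*(X,\Lambda)$ is a quasi-isomorphism.
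\end{lemma}

\begin{proof}
The module $H^*(X,\Lambda)=H^*(X,\Z)\otimes\Lambda$ is free of rank $2^k$, with trivial $G$-action. Give $C^*(X_G,\Lambda)$ the Serre filtration. Multiplication by $R^i$ raises this filtration by $i$, and $E_1^{i,q}=R^i\otimes H^q(X,\Lambda)$. We filter a free $R$-module with a given basis by the degree of the coefficients.

We construct, by induction on $n$, a filtered map $\varphi:M_{<n}\to C^*(X_G,\Lambda)$ from a semifree module with basis in degrees less than $n$, which identifies $E_1(M_{<n})$ with the rows $q<n$. Start with $M_{<0}=0$. Given $M_{<n}$, the $E_1$-page of $\Cone(\varphi)$ consists of the rows $q\geq n$. So every element of $E_2^{0,n}=H^n(X,\Lambda)$ is a permanent cycle there. Thus for each element $\overline e$ of a basis of $H^n(X,\Lambda)$, we can find a cocycle $\mu\in M_{<n}$ of degree $n+1$, and a cochain $\alpha$ with $d\alpha=\varphi(\mu)$, such that $\alpha|_X$ represents $\overline e$. Adjoin a basis element $e$ of degree $n$, with $de=\mu$ and $\varphi(e)=\alpha$. For degree reasons the coefficients of $\mu$ lie in $R^{\geq2}$, so the resulting module $M_{<n+1}$ has the required $E_1$-page.

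For large $n$, the map from $M=M_{<n}$ is an isomorphism on $E_1$, hence a quasi-isomorphism. The complex $M\otimes_R\Lambda$ has zero differential, and its basis maps to cocycles representing a basis of $H^*(X,\Lambda)$.
\end{proof}

The finite-dimensionality of $X$ enters through the next lemma, which is the easy half of Quillen's description of the dimension of an equivariant cohomology ring \cite{Qui71}.

\begin{lemma}\label{lem_parameters}
Let $0\leq\sigma\leq r$, and suppose that every isotropy group of $G$ on $X$ can be generated by $\sigma$ elements. Let $I=\ker(\Lambda[t]\to H^*(X_G,\Lambda))$. Then there are homogeneous polynomials $g_1,\dots,g_\sigma\in\Lambda[t]$ of positive degree, and an integer $\nu\geq1$, such that
\[ t_1^\nu,\dots,t_r^\nu\in I+(g_1,\dots,g_\sigma). \]
\end{lemma}

\begin{proof}
Each isotropy group $H$ lies in a direct summand of $G$ isomorphic to $\Lambda^\sigma$. The first Chern classes of the characters that are trivial on this summand give $r-\sigma$ linear forms in $\Lambda[t]$, linearly independent modulo $p$, which restrict to zero on $BH$. Let $J_H$ be the ideal they generate, and let $J$ be the product of the finitely many $J_H$.

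A homogeneous element of $J$ restricts to zero on every orbit. The complex $X$ is covered by $\dim X+1$ invariant open sets, each equivariantly homotopy equivalent to a disjoint union of orbits. So such an element is nilpotent in $H^*(X_G,\Lambda)$. It follows that the graded $\F_p$-algebra $\Lambda[t]/(I,p)$ has Krull dimension at most $\sigma$. Choose $g_1,\dots,g_\sigma$ to include lifts of a homogeneous system of parameters for it. Since $p$ is nilpotent in $\Lambda$, each $t_j$ is then nilpotent modulo $I+(g_1,\dots,g_\sigma)$.
\end{proof}

\section{Passage to characteristic zero}\label{sec_limit}

This section treats homocyclic groups that act trivially on cohomology. The general statements will be reduced to this case in \S\ref{sec_deduction}.

\begin{theorem}\label{thm_special}
Fix a prime $p$ and integers $k,r\geq1$. There is an integer $N_0$ with the following property. Let $N\geq N_0$, let $\sigma\geq 0$, and let $G=(\Z/p^N)^r$ act on a cohomology product $X$ of $k$ spheres. Suppose that:
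\begin{enumerate}
\item $G$ acts trivially on $H^*(X,\Z)$.
\item Every isotropy group can be generated by $\sigma$ elements.
\end{enumerate}
Then $r\leq k_o(X)+\sigma$.
\end{theorem}

\para Suppose that the theorem is false. Then there are counterexamples $(X_i,G_i)$ for $i\geq1$, with $G_i=T[p^{N_i}]$ and $N_i\to\infty$. After passing to a subsequence, we can assume that $k_o$, $k_e$ and $\sigma$ are independent of $i$, and that
\begin{equation}\label{eqn_assumption}
r>k_o+\sigma.
\end{equation}
The dimensions of the spheres may vary with $i$ in any way. Put $\Lambda_i=\Z/p^{N_i}$.

Choose a non-principal ultrafilter $\cF$ on the set of indices $i$, and write $\prod_\cF$ for ultraproducts along it. We apply \S\ref{sec_algebra} with $\Gamma=\prod_\cF\Z$. Given a sequence $(C_i)$ of cochain complexes of abelian groups, define a $\Gamma$-complex $U(C_i)$ by
\[ U(C_i)^{\gamma,j}=\Q\otimes_\Z\prod\nolimits_\cF C_i^{\,2\gamma_i+j},\qquad \gamma=(\gamma_i)\in\Gamma,\ j\in\Z. \]
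The functor $U$ is exact, so it commutes with cohomology. A sequence of homogeneous elements $c_i\in C_i$ has constant parity $j\in\{0,1\}$ along $\cF$. It therefore defines a homogeneous element of $U(C_i)$, in the bidegree $(\gamma,j)$ for which $2\gamma_i+j=\deg c_i$.

If the $C_i$ are $\cE$-algebras, then $U(C_i)$ is an $\cE$-algebra in $\Gamma$-complexes, with each operation applied termwise. The signs are correct because the integers $2\gamma_i$ are even. Normalised cochains are naturally $\cE$-algebras, in a way that extends the cup product \cite{BF04}. We thus have $\cE$-algebras
\begin{gather*}
\bT=U(C^*(BT,\Lambda_i)),\qquad \bR=U(C^*(BG_i,\Lambda_i)),\qquad \bK=U(\Lambda_i),\\
\bA=U(C^*((X_i)_{G_i},\Lambda_i)),\qquad \bF=U(C^*(X_i,\Lambda_i)),
\end{gather*}
and a commutative diagram
\begin{equation}\label{eqn_diagram}
\begin{CD}
\bT @>>> \bR @>>> \bA\\
@. @VVV @VVV\\
{} @. \bK @>>> \bF.
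\end{CD}
\end{equation}
The map $\bR\to\bK$ has a section, induced by the maps from $BG_i$ to a point. Let
\[ P=H(\bT)=U(\Lambda_i[t]). \]

\begin{lemma}\label{lem_limit}\leavevmode
\begin{enumerate}
\item $P$ is admissible, and $P\to H(\bK)$ identifies $H(\bK)$ with $P_0=P/P_+$.
\item There are classes $s_1,\dots,s_r\in H^{0,1}(\bR)$ whose square-free monomials form a basis of $H(\bR)$ over $P$.
\item As a right module over the associative algebra $\bR$, $\bA$ is quasi-isomorphic to a finite semifree module. The natural map $\bA\otimes^{\mathbb{L}}_{\bR}\bK\to\bF$ is a quasi-isomorphism.
\item The $P_0$-algebra $H(\bF)$ has the form described in Proposition \ref{prop_model}(2), with $a=k_o$ and $b=k_e$.
\item Let $\lambda=p+1$. The $\cE$-algebras $\bT$ and $\bK$ have endomorphisms $\psi$ that commute with $\bT\to\bK$, and act by $\lambda^w$ on cohomology in bidegree $(\gamma,2w)$.
\end{enumerate}
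\end{lemma}

\begin{proof}
(1) Only the flatness needs an argument. Let $\kappa=\Q\otimes\prod_\cF\Lambda_i$, and let $u\in P^{-1,2}$ be the element given by the constant sequence $1$. Then $P_0=\kappa[u^{\pm1}]$ and $P_{2\gamma}=P^{\gamma,0}\otimes_\kappa P_0$. It is therefore enough to show that an ultraproduct $V$ of free $\Lambda_i$-modules is flat over $\prod_\cF\Lambda_i$. Every finitely generated ideal of this ring is principal. If $cv=0$, with $c$ in the ring and $v\in V$, then $v=c'v'$ for some $c'$ with $cc'=0$. Both statements can be checked termwise. Together they show that $J\otimes V\to V$ is injective for every finitely generated ideal $J$, which is the criterion for flatness.

(2) This follows from Lemma \ref{lem_BG}, since $U$ commutes with finite direct sums.

(3) Let $M_i$ be the modules of Lemma \ref{lem_HB}. Each has an ordered basis of the same size $2^k$, with strictly triangular differential. The $2^k$ sequences of basis elements therefore form a finite semifree basis of $U(M_i)$ over $\bR$. In particular, $U(M_i)\otimes_\bR\bK$ is the result of applying $U$ to the complexes $M_i\otimes_{C^*(BG_i,\Lambda_i)}\Lambda_i$. Both claims now follow from Lemma \ref{lem_HB} and the exactness of $U$.

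(4) The sequences of generators of the rings $H^*(X_i,\Lambda_i)$ define $k_o$ odd and $k_e$ even elements of $H(\bF)$. They have positive degree and square zero, and their $2^k$ square-free monomials form a basis over $P_0$.

(5) The $\lambda$th power map of $T$ induces a pointed self-map of $BT$, which acts on $H^{2n}(BT,\Lambda_i)$ by $\lambda^n$. This gives an endomorphism of $\bT$ lying over the identity of $\bK$. As $\lambda$ is a unit in each $\Lambda_i$, we can also multiply the part of $\Gamma$-degree $\gamma$ by the sequence $(\lambda^{-\gamma_i})$. This is an automorphism of both $\cE$-algebras, because the operations are $\Lambda_i$-multilinear and add $\Gamma$-degrees. Let $\psi$ be the composite of the two maps. On cohomology in bidegree $(\gamma,2w)$ it acts termwise by $\lambda^{\gamma_i+w}\lambda^{-\gamma_i}=\lambda^w$.
\end{proof}

\para We now apply the functor $W$ of Lemma \ref{lem_rectification} to the diagram \eqref{eqn_diagram}, to the section $\bK\to\bR$, and to the endomorphisms $\psi$. The new diagram is joined to the old one by a chain of termwise quasi-isomorphisms of diagrams of associative algebras. All the assertions of Lemma \ref{lem_limit} are preserved by such quasi-isomorphisms. We may therefore assume that all five algebras in \eqref{eqn_diagram} are commutative, and we keep the same notation for them.

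\begin{proposition}\label{prop_base_change}
There is a commutative $P$-algebra $A$ that satisfies the hypotheses of Proposition \ref{prop_model} with $a=k_o$ and $b=k_e$, and for which
\[ \ker(P\to H(\bA))\subset\ker(P\to H(A)). \]
\end{proposition}

\begin{proof}
By Lemma \ref{lem_formality} and Lemma \ref{lem_limit}(5), there is a commutative diagram
\[
\begin{CD}
\bT @<<< \bT' @>>> P\\
@VVV @VVV @VVV\\
\bK @<<< \bK' @>>> P_0
\end{CD}
\]
in which the horizontal arrows are quasi-isomorphisms. Choose cocycles in $\bR$ representing $s_1,\dots,s_r$. Since $\bR\to\bK$ has a section and $H^{0,1}(\bK)=0$, we can choose them to map to zero in $\bK$. Let
\[ S=\bT'\otimes\textstyle\bigwedge(s_1,\dots,s_r),\qquad ds_j=0. \]
Our choices define a morphism $S\to\bR$, which is a quasi-isomorphism by Lemma \ref{lem_limit}(2). Sending each $s_j$ to zero defines morphisms $S\to P$ and $S\to\bK'$. We obtain a commutative diagram
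\[
\begin{CD}
\bR @<<< S @>>> P\\
@VVV @VVV @VVV\\
\bK @<<< \bK' @>>> P_0.
\end{CD}
\]

Factor $S\to\bA$ as $S\to\widetilde A\to\bA$, with $\widetilde A$ semifree over $S$ and the second map a quasi-isomorphism. Define $A=\widetilde A\otimes_SP$. By Lemma \ref{lem_limit}(3), the $S$-module $\widetilde A$ is homotopy equivalent to a finite semifree module. So $A$ satisfies hypothesis (1) of Proposition \ref{prop_model}.

Next, consider the morphisms of $\bK'$-algebras
\[ \overline A=\widetilde A\otimes_SP_0\longleftarrow\widetilde A\otimes_S\bK'\longrightarrow\bF. \]
The first is a quasi-isomorphism because $\widetilde A$ is semifree, and the second is one by Lemma \ref{lem_limit}(3). Hypothesis (2) now follows from Lemma \ref{lem_limit}(4).

Finally, the composites $\bT'\to\widetilde A\to A$ and $\bT'\to P\to A$ are equal. Taking cohomology, we see that $P\to H(A)$ factors through the map $P\to H(\widetilde A)=H(\bA)$.
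\end{proof}

\para Let $\widetilde P=U(\Z[t])$, where the $t_j$ again have degree $2$. The reduction map $\widetilde P\to P$ is surjective, and its kernel is generated by the element $\varpi=(p^{N_i})$. We write $\widetilde P_+$ for the part of $\widetilde P$ of positive degree. We also put
\[ L=\prod\nolimits_\cF\overline{\Q}_p,\qquad \cO=\Big(\prod\nolimits_\cF\overline{\Z}_p\Big)[1/p]\subset L. \]
Then $\cO$ is a valuation ring of the field $L$, so it is integrally closed in $L$. The element $\varpi$ is \emph{not} a unit of $\cO$: otherwise there would be an integer $c$ with $N_i\leq c$ for $\cF$-almost all $i$.

\begin{lemma}\label{lem_point}
Let $y_1,\dots,y_b$ be even variables of positive degree, and let $m<r$. Let
\[ q_1,\dots,q_m\in\widetilde P[y_1,\dots,y_b],\qquad h_l\in y_l^2+\widetilde P_+[y_1,\dots,y_b]\quad(1\leq l\leq b) \]
be homogeneous of positive degree. Then there is a ring homomorphism
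\[ e:\widetilde P[y_1,\dots,y_b]\to\cO \]
with the following properties:
\begin{enumerate}
\item $e$ kills all the $q_l$ and $h_l$, and $e(\varpi)=\varpi$.
\item There is an index $j$ such that, for every sequence $(\nu_i)$ of positive integers, $e$ sends $(t_j^{\nu_i})\in\widetilde P$ to a unit.
\end{enumerate}
\end{lemma}

\begin{proof}
The $q_l$ and $h_l$ have finitely many coefficients in $\widetilde P$ altogether. So there is an integer $D\geq 1$ such that the $Dq_l$ and $Dh_l$ are represented by sequences of polynomials $q_{l,i},h_{l,i}\in\Z[t,y]$. Write $\deg y_l=(2w_{l,i})_i$. For $\cF$-almost all $i$, the integers $w_{l,i}$ are positive, and the $q_{l,i}$ and $h_{l,i}$ are homogeneous of positive weight when $t_j$ has weight $1$ and $y_l$ has weight $w_{l,i}$. We can also arrange that
\[ h_{l,i}\equiv Dy_l^2 \pmod{(t_1,\dots,t_r)}. \]

Fix such an $i$. We have $m+b$ polynomials in $r+b$ variables, all vanishing at the origin. Since $m<r$, Krull's height theorem shows that they have a common zero $(\tau_i,\eta_i)\neq0$ in $\overline{\Q}_p^{\,r}\times\overline{\Q}_p^{\,b}$. The congruence for $h_{l,i}$ shows that $\tau_i\neq0$. By homogeneity we can rescale the zero so that $\tau_i\in\overline{\Z}_p^{\,r}$, and so that some coordinate of $\tau_i$ is a unit. The position $j$ of this coordinate can be taken constant along $\cF$.

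Termwise evaluation at $(\tau_i,\eta_i)$ defines a ring homomorphism $e:\widetilde P[y]\to L$. It satisfies (1) and (2), and $e(\widetilde P)\subset\cO$. It remains to show that each $e(y_l)$ lies in $\cO$.

Every monomial in the $y$'s that occurs in $h_l-y_l^2$ has degree less than $2\deg y_l$, because its coefficient has positive degree. As $e(h_l)=0$, the image under $e$ of a monomial divisible by $y_l^2$ is an $\cO$-linear combination of images of monomials of smaller degree. The degrees of the monomials form a well-ordered set. By induction, the ring $\cO[e(y_1),\dots,e(y_b)]$ is spanned over $\cO$ by the images of the $2^b$ square-free monomials. So each $e(y_l)$ is integral over $\cO$, and therefore lies in $\cO$.
\end{proof}

We can now reach a contradiction.

\begin{proof}[Proof of Theorem \ref{thm_special}]
Apply Lemma \ref{lem_parameters} to each $(X_i,G_i)$, obtaining an ideal $I_i$, polynomials $g_{1,i},\dots,g_{\sigma,i}$, and an integer $\nu_i$. The polynomials define homogeneous elements $g_1,\dots,g_\sigma\in P$ of positive degree. Write $t_j^\nu$ for the element $(t_j^{\nu_i})$. Since $U(I_i)=\ker(P\to H(\bA))$, we have
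\[ t_1^\nu,\dots,t_r^\nu\in\ker(P\to H(\bA))+(g_1,\dots,g_\sigma). \]
By Propositions \ref{prop_base_change} and \ref{prop_model}, it follows that
\[ t_1^\nu,\dots,t_r^\nu\in(f_1,\dots,f_{k_o},\ g_1,\dots,g_\sigma,\ h_1,\dots,h_{k_e})\subset P[y_1,\dots,y_{k_e}], \]
where the $f_l$ and $h_l$ are as in Proposition \ref{prop_model}. Lift the $f_l$, $g_l$ and $h_l$ to homogeneous elements $\widetilde f_l$, $\widetilde g_l$ and $\widetilde h_l$ of $\widetilde P[y]$, with $\widetilde h_l\in y_l^2+\widetilde P_+[y]$. In $\widetilde P[y]$ we then have
\begin{equation}\label{eqn_membership}
t_1^\nu,\dots,t_r^\nu\in(\widetilde f_1,\dots,\widetilde f_{k_o},\ \widetilde g_1,\dots,\widetilde g_\sigma,\ \widetilde h_1,\dots,\widetilde h_{k_e},\ \varpi).
\end{equation}

By \eqref{eqn_assumption}, Lemma \ref{lem_point} applies with $m=k_o+\sigma$, taking for the $q_l$ the elements $\widetilde f_l$ and $\widetilde g_l$. Apply the resulting homomorphism $e$ to \eqref{eqn_membership}. We find that $\varpi\cO$ contains a unit. This is impossible, since $\varpi$ is not a unit of $\cO$.
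\end{proof}

\section{Deduction of the main results}\label{sec_deduction}

By a theorem of Minkowski, the finite subgroups of $\GL_{2^k}(\Z)$ have bounded order. Fix $c=c(p,k)$ such that every finite $p$-subgroup has order at most $p^c$.

\begin{theorem}\label{thm_isotropy}
Fix a prime $p$ and integers $k,r\geq1$. There is an integer $N_1$ with the following property. If $N\geq N_1$ and $(\Z/p^N)^r$ acts on a cohomology product $X$ of $k$ spheres, then the stabiliser of some point of $X$ contains an elementary abelian subgroup of rank at least $r-k_o(X)$.
\end{theorem}

\begin{proof}
Take $N_1=N_0+c$, with $N_0$ as in Theorem \ref{thm_special}. The subgroup of $p^c$th powers is isomorphic to $(\Z/p^{N-c})^r$, and acts trivially on $H^*(X,\Z)$. Let $\sigma$ be the largest value of $d(H)$ as $H$ runs over its isotropy groups. Theorem \ref{thm_special} gives $\sigma\geq r-k_o(X)$. An abelian $p$-group $H$ contains an elementary abelian subgroup of rank $d(H)$, so this proves the theorem.
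\end{proof}

\begin{corollary}\label{cor_free}
Fix a prime $p$ and an integer $k\geq1$. There is an integer $N(p,k)\geq 1$ such that if $N\geq N(p,k)$ and $(\Z/p^N)^r$ acts freely on a cohomology product $X$ of $k$ spheres, then $r\leq k_o(X)$.
\end{corollary}

\begin{proof}
If $r>k_o(X)$, we can pass to a subgroup and assume that $r=k_o(X)+1$. So it suffices to take the largest of the integers $N_1$ of Theorem \ref{thm_isotropy} for $1\leq r\leq k+1$.
\end{proof}

\para To treat non-abelian groups, we need the following facts about a powerful finite $p$-group $H$. Write $d_i=d(H^{p^i})$.
\begin{itemize}
\item Each $H^{p^i}$ is powerful, $(H^{p^i})^{p^j}=H^{p^{i+j}}$, and $[H^{p^i}:H^{p^{i+1}}]=p^{d_i}$ \cite[Theorem 2.7]{DDMS99}.
\item We have $\rk(H)=d(H)$ \cite[Theorem 2.9]{DDMS99}. In particular, the sequence $(d_i)$ is non-increasing.
\item For every $j\geq0$, the number of elements $x\in H$ with $x^{p^j}=1$ is equal to $[H:H^{p^j}]$. See \cite{FA07} for a proof that covers all primes.
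\end{itemize}

\begin{lemma}\label{lem_powerful}
Let $R,N\geq1$ and $a\geq0$ be integers, and put $n=R(R+1)N$. Let $H$ be a powerful finite $p$-group with $d(H)\leq R$, which has no subgroup isomorphic to $(\Z/p^N)^{a+1}$. Then $\rk(H^{p^n})\leq a$.
\end{lemma}

\begin{proof}
Suppose not, so that $R\geq d_0\geq\dots\geq d_n\geq a+1$. Divide $\{0,\dots,n-1\}$ into $R$ consecutive blocks of length $(R+1)N$. The sequence $(d_i)$ drops fewer than $R$ times in this range, so it is constant on one of the blocks. Let $i$ be the first index of that block, and let $d\geq a+1$ be the constant value.

Put $K=H^{p^i}$ and $K'=K^{p^{RN}}$, and let $\Omega=\{x\in K\mid x^{p^N}=1\}$. Both $K$ and $K'$ are powerful, and
\[ [K:K^{p^N}]=[K':(K')^{p^N}]=p^{dN}. \]
So each of them has exactly $p^{dN}$ elements of order dividing $p^N$. Hence $|\Omega|=p^{dN}$ and $\Omega\subset K'$.

An element of $K$ permutes $\Omega$ by conjugation, with orbits of $p$-power size at most $p^{RN}$. Its $p^{RN}$th power therefore centralises $\Omega$. Thus $K'$ centralises $\Omega$, and so the elements of $\Omega$ commute with one another. It follows that $\Omega$ is an abelian subgroup of $K$. It has order $p^{dN}$, exponent dividing $p^N$, and at most $d$ generators. So $\Omega\cong(\Z/p^N)^d$, contrary to our hypothesis.
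\end{proof}

\begin{theorem}\label{thm_pgroups}
Fix a prime $p$ and an integer $k\geq1$. There is a constant $C(p,k)$ with the following property. If a finite $p$-group $G$ acts freely on a cohomology product $X$ of $k$ spheres, then $G$ has a characteristic subgroup $G_0$ with $[G:G_0]\leq C(p,k)$ and $\rk(G_0)\leq k_o(X)$.
\end{theorem}

\begin{proof}
In this proof, `bounded' means bounded in terms of $p$ and $k$.

We first bound the rank of an elementary abelian subgroup $E\leq G$. The subgroup $E'$ that acts trivially on $H_*(X,\Z)$ has index at most $p^c$. Browder's theorem \cite[Theorem 1.1]{Bro83} states that if a finite group $E'$ acts freely on a connected finite-dimensional complex $X$, then $|E'|$ divides the product over $j\geq 1$ of the exponents of the groups $H^{j+1}(E',H_j(X,\Z))$. In our case each of these groups is killed by $p$, and at most $2^k-1$ of them are non-zero. So $E$ has rank at most $r_0=c+2^k-1$.

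We next bound $\rk(G)$. Let $B$ be a maximal abelian normal subgroup of $G$. Then $d(B)\leq r_0$, and $B$ is its own centraliser, so $G/B$ embeds in $\Aut(B)$. Every automorphism of $B$ lifts to an automorphism of $\Z_p^{d(B)}$, so $\Aut(B)$ is a quotient of a closed subgroup of $\GL_{r_0}(\Z_p)$. That group has finite rank \cite[Theorem 5.2]{DDMS99}. Hence $\rk(G)\leq R$ for some bounded $R\geq1$.

By \cite[Theorem 2.13]{DDMS99}, a finite $p$-group of rank at most $R$ has a powerful characteristic subgroup whose index is bounded in terms of $p$ and $R$. Let $H$ be such a subgroup of $G$. By Corollary \ref{cor_free}, $H$ satisfies the hypotheses of Lemma \ref{lem_powerful} with $a=k_o(X)$ and $N=N(p,k)$. Take $G_0=H^{p^n}$, with $n$ as in that lemma. Then $G_0$ is characteristic in $G$, we have $\rk(G_0)\leq k_o(X)$, and the index $[H:G_0]\leq p^{Rn}$ is bounded.
\end{proof}

\begin{remark}
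The bound $k_o(X)$ is attained, by the subgroups $(\Z/p^N)^{k_o}$ of a torus. The passage to a subgroup cannot be omitted, even when $k=1$: the quaternion group of order $8$ acts freely on $S^3$ and is not cyclic.
\end{remark}

\begin{corollary}\label{cor_uniform}
Let $H$ be a uniform pro-$p$ group of dimension $d\geq 1$, and let $G=H/H^{p^N}$. If $N$ is sufficiently large in terms of $p$ and $d$, then $h(G)=r(G)=d$.
\end{corollary}

\begin{proof}
Since $H$ is uniform, the elements of $G$ of order dividing $p$ form the central subgroup $Z=H^{p^{N-1}}/H^{p^N}\cong(\Z/p)^d$ (see \cite[Chapter 4]{DDMS99}). So $r(G)=d$.

Let $\chi_1,\dots,\chi_d$ be a basis of the group of complex characters of $Z$. The group $Z$ acts on the induced representation $\operatorname{Ind}_Z^G\chi_j$ through the character $\chi_j$. It therefore acts freely on the product of the unit spheres of these $d$ representations. Every non-trivial subgroup of $G$ meets $Z$ non-trivially, so $G$ also acts freely on this product. Thus $h(G)\leq d$.

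For the opposite inequality, note that $H^{p^{\lceil N/2\rceil}}/H^{p^N}$ is a subgroup of $G$ isomorphic to $(\Z/p^{\lfloor N/2\rfloor})^d$. If $\lfloor N/2\rfloor\geq N(p,k)$ for all $1\leq k<d$, then Corollary \ref{cor_free} shows that $h(G)\geq d$.
\end{proof}

\end{document}
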